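\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The D2 problem and $PD_3$-complexes for Milnor's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Wall's D2 problem for the groups $Q(8n,k,1)$, $Q(16n,k,l)$ and $P''_{48n}$ of Milnor's list, and for their products with cyclic groups of coprime order. Hence finite $PD_3$-complexes with these fundamental groups have cell structures with a single 3-cell. Among the finite groups of cohomological period 4 only one family is left undecided.
\end{abstract}

\maketitle

Wall showed that a finite $PD_3$-complex is obtained, up to homotopy, by adding one 3-cell to a finite complex of cohomological dimension at most 2 \cite[Theorem 2.4]{Wa67}. He left open whether the latter may be taken to be 2-dimensional. A group $G$ has the {\it D2 property} if every finite complex of cohomological dimension at most 2 with fundamental group $G$ is homotopy equivalent to a finite 2-complex. Some infinite groups are now known to lack this property \cite{Op26,BBMN}, but the problem is open for finite groups.

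The finite groups relevant to Wall's question have cohomological period dividing 4. Milnor's list of such groups \cite{Mi57} has two families, $Q(8n,k,l)$ and $P''_{48n}$, which in general are neither metacyclic nor 3-manifold groups. Nevertheless some of the groups $Q(8p,q,1)$ are realized by finite $PD_3$-complexes \cite{Mg85}. Nicholson, extending work of Johnson \cite{Jo03}, proved the D2 property for groups of period 4 with a balanced presentation and at most two 1-dimensional quaternionic representations \cite{Ni21}. This applies to $Q(16,k,1)$. When there are more such representations cancellation fails, and one must find a presentation for each of many projective modules. This has been done for the quaternion groups of orders 24, 28 and 32 \cite{MP21,Ni21,HN25}.

We shall prove the D2 property for every finite group of period 4, {\it except} for the groups $Q(8n,k,l)\times\Z/d$ with $n$ odd and $n,k,l>1$. For these we obtain only a partial result. The main work is for $Q(8,k,l)\cong Q(8k,l,1)$.

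Our starting point is Hillman's construction of a $PD_3$-complex with group $S_3*_{\Z/2}S_3$ \cite{Hi04}. There a generator is adjoined together with one relation, which conjugates it to its square. Its order costs no further relation, and the Fox-Lyndon matrix gains a single diagonal entry. We use the relation $zw^az^{-1}=w^{a+1}$, as in \cite{Hi12}, and also insert $w$ in the old relators, so that $w$ dies. The group is then unchanged, while $\pi_2$ is replaced by a submodule of finite index. The presentations are given in \S1. In \S2 we use Ratner's theorem to show that such submodules are plentiful enough, and in \S\S3 and 4 we draw the conclusions.

Relations forcing coprime orders were used to realize exotic modules by Dunwoody \cite{Du76}, and the search for short presentations of groups of this kind goes back to Neumann \cite{Ne85}. The idea of applying Ratner's theorem to ideal classes in definite quaternion algebras is due to Vatsal \cite{Va02}.

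\section{Presentations for Milnor's groups}

If $G$ is a finite group let $\Lambda=\Z[G]$ and $A=\Q[G]$. Modules are finitely generated left modules, and a subscript $p$ shall denote $p$-adic completion. Throughout, $a\geq0$ is an integer and $b=a+1$.

Let $Q(8n)=\langle x,y\mid yxy^{-1}=x^{-1},\,x^{2n}=y^2\rangle$. If $2n$, $k$ and $l$ are pairwise coprime then $Q(8n,k,l)=(\Z/k\times\Z/l)\rtimes Q(8n)$, where $x$ inverts both factors, while $y$ inverts the first and centralizes the second. When $n$ is odd this is $(\Z/n\times\Z/k\times\Z/l)\rtimes Q(8)$, with $Q(8)$ acting through its three nontrivial characters, and so $n$, $k$ and $l$ may be permuted. For $n$ odd, $P''_{48n}$ is the pullback of the binary octahedral group $O^*$ and the dihedral group $D_{6n}$ of order $6n$ over $S_3$. In a product $B\times\Z/d$ we always assume that $(d,|B|)=1$.

Let $k,l,d$ be odd and pairwise coprime. Choose odd integers $e>0$ and $f$ with $el+fk=kl+d$. Then $(e,2k)=(f,2l)=1$. We write $X=x^e$ and $Y=y^f$.

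\begin{lemma}\label{star}
The group $G=Q(8,k,l)\times\Z/d$ has the presentation
\[
\langle x,y,t,z\mid x^2=t^l,\ y^2=t^k,\ z^2=t^{kl},\ XY=z\rangle,
\]
and is generated by $X$ and $Y$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group presented. The element $\gamma=t^{kl}=x^{2k}=y^{2l}=z^2$ is central. Since $x\in\langle X,\gamma\rangle$, $y\in\langle Y,\gamma\rangle$ and $t\in\langle x^2,y^2\rangle$, the group is generated by $X$ and $Y$. Now $X^2Y^2=\gamma t^d$, and so
\[
zt^{-d}z^{-1}=zY^{-2}X^{-2}z=Xz^{-1}Y=\gamma^{-1}XzY=t^d.
\]
Taking $kl$th powers gives $\gamma^{2d}=1$. In $\Gamma/\langle\gamma\rangle$ the element $z$ inverts $t$, since $(d,kl)=1$. Hence $X$ inverts $y^2$ and $Y$ inverts $x^2$ there, and so $\langle t\rangle$ is normal, of index at most 4. Thus $|\Gamma|\leq8kld$.

Let $v_1,v_2$ generate $\Z/k$ and $\Z/l$, and let $\mathbf{i},\mathbf{j}$ be generators of $Q(8)$ which centralize $v_1$ and $v_2$, respectively. Then $x\mapsto\mathbf{i}v_1^l$, $y\mapsto\mathbf{j}v_2^k$, $t\mapsto\mathbf{i}^2v_1^2v_2^2$ defines an epimorphism to $Q(8,k,l)$. Also $x\mapsto l$, $y\mapsto k$, $t\mapsto2$ defines an epimorphism to $\Z/d$. Hence $\Gamma\cong G$.
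\end{proof}

\begin{lemma}\label{starw}
Let $G$ be as in Lemma \ref{star}, let $a>0$ and $c$ be integers, and let $\beta=1+ac(1+z)X\in\Lambda$. If $\beta$ is a unit in $\Lambda_p$ for every prime $p$ dividing $b^{|G|}-a^{|G|}$ then
\[
\langle x,y,t,z,w\mid x^2=t^l,\ y^2=t^k,\ w^az^2=t^{kl},\ Xw^{a^2c}Y=z,\ zw^az^{-1}=w^b\rangle
\]
is a presentation for $G$, in which $w=1$.
\end{lemma}

\begin{proof}
The element $\gamma=t^{kl}$ still commutes with $x$ and $y$. Since $\gamma=w^az^2$, we have $\gamma z\gamma^{-1}=w^{-1}z$ and $\gamma w^{a^2}\gamma^{-1}=w^{b^2}$. Conjugating the fourth relation by $\gamma$ gives $Xw^{b^2c}Y=w^{-1}z$. Therefore
\[
X^{-1}wX=w^q,\quad\text{where }q=-(a+b)c.
\]
On conjugating $w^{b^{2e}}$ by $X^{2k}=\gamma^e$ we find that $w^{b^{2e}q^{2k}}=w^{a^{2e}}$. These exponents are distinct, and so $w$ has finite order. The order is prime to $ab$, since $w^a$ and $w^b$ are conjugate. Hence $\langle w\rangle$ is normalized by $z$ and $X$, therefore by $Y$ and $\gamma$, and therefore by $x$, $y$ and $t$. The quotient by $\langle w\rangle$ is $G$.

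Suppose that a prime $p$ divides the order of $w$. Then $G$ acts on $\langle w\rangle/\langle w^p\rangle$ through a character $\phi:G\to\mathbb{F}_p^\times$ with $\phi(z)=b/a$ and $q\phi(X)=1$. Thus $p$ divides $b^{|G|}-a^{|G|}$ and $\phi(\beta)=1-q\phi(X)=0$, contrary to hypothesis. Hence $w=1$.
\end{proof}

Next let $n,j,m$ be pairwise coprime positive integers, with $m$ odd and with $n$ even if $m>1$, and let $\sigma^2\equiv1$ mod $m$. Let $G(n,j,m,\sigma)$ be the group of order $4njm$ with presentation
\[
\langle x,y,u\mid yxy^{-1}=x^{-1},\ x^n=y^{2j},\ u^m=1,\ xux^{-1}=u^{-1},\ yuy^{-1}=u^\sigma\rangle.
\]
Then $Q(8n,k,l)\times\Z/d\cong G(2n,d,kl,\sigma)$, for suitable $\sigma$. If $n$ is odd and $i\geq2$ then $(\Z/n\rtimes_{-1}\Z/2^i)\times\Z/d\cong G(n,2^{i-2}d,1,1)$.

\begin{lemma}\label{klein}
If $c\equiv\sigma$ mod $m$ and $(a+b,\,c^{2j}-(-1)^n)=m$ then $G(n,j,m,\sigma)$ has the presentation
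\[
\langle x,y,u\mid yxy^{-1}x,\ xu^ax^{-1}u^{-b},\ u^{ac}yu^by^{-1}x^ny^{-2j}\rangle.
\]
In particular, this is so if $a=(m-1)/2$ and $c=\sigma$.
\end{lemma}

\begin{proof}
Let $v=yuy^{-1}$ and $r=x^ny^{-2j}$. The first two relators imply that $xv^bx^{-1}=v^a$ and that $x$ commutes with $r$. Hence $x$ commutes with $u^{ac}v^b$. Thus $u^{bc}v^a=u^{ac}v^b$, and so $v=u^c$. But then $xv^ax^{-1}=v^b$ also. Hence $xvx^{-1}=v^{-1}$ and $v^{a+b}=1$. It follows that $xux^{-1}=u^{-1}$, $u^{a+b}=1$ and $r=1$. Since $x^n=y^{2j}$ the order of $u$ also divides $c^{2j}-(-1)^n$, and so $u^m=1$. Conversely, the three relators are trivial in $G(n,j,m,\sigma)$.
\end{proof}

\begin{lemma}\label{oct}
The group $P''_{48n}\times\Z/d$ has a balanced presentation.
\end{lemma}

\begin{proof}
Write $n=2j+1$ and $d=|9-4i|$. Let
\[
\Gamma=\langle s,t\mid s^2=t^4,\ x^3=h^iu^{3j}\rangle,
\]
where $h=s^2$, $x=st$, $x'=s^{-1}xs$ and $u=x'x^{-1}$. Then $h$ is central and $s$ inverts $u$, while $x$ commutes with $u^{3j}$. Hence $\langle h,u^{3j}\rangle$ is normal, with quotient $S_4$, and the subgroup $\Gamma^+=\langle h,x,x'\rangle$ of index 2 is a central extension of $A_4$. Since $H_2(A_4;\Z)=\Z/2$, the commutator subgroup of $\Gamma^+$ has order at most 8. In its abelianization we have
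\[
2x+2x'=3h,\qquad 3x=ih+3j(x'-x),\qquad 3x'=ih+3j(x-x'),
\]
and this system has determinant $\pm3nd$. Thus $|\Gamma|\leq48nd$.

We may map $\Gamma$ onto $D_{6n}$ by sending $s$ and $t$ to generating reflections, and onto $\Z/d$ by $s\mapsto2$, $t\mapsto1$. We may also lift the images of $s,t$ in $S_4$ to $O^*$. The second relation then holds up to sign, and this may be corrected by changing the sign of $t$. The largest common quotient of $O^*$ and $D_{6n}$ is $S_3$, and so these maps together give an epimorphism to $P''_{48n}\times\Z/d$.
\end{proof}

\section{Projective modules}

An {\it algebraic $2$-complex} is a complex $C_2\to C_1\to C_0$ of free $\Lambda$-modules with $H_0=\Z$ and $H_1=0$. The group $G$ has the D2 property if and only if every algebraic 2-complex is chain homotopy equivalent to the Fox-Lyndon complex of a presentation for $G$. (See \cite{Jo03} or \cite[\S2]{Ni21}.)

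Suppose that $G$ has period dividing 4, and fix a generator of $H^4(G;\Z)$. If $C$ is an algebraic 2-complex and $J=H_2(C)$ then $\mathrm{Ext}^1_\Lambda(J,\Z)\cong H^4(G;\Z)$, and the generator determines an extension
\[
0\to\Z\to P(C)\to J\to0.
\]
The connecting homomorphisms in Tate cohomology are the periodicity isomorphisms. Hence $P(C)$ is cohomologically trivial, and so projective. Its rank is $\chi(C)\geq1$. The next lemma is essentially due to Johnson and Nicholson \cite{Jo03,Ni21}.

\begin{lemma}\label{class}
Let $C$ and $C'$ be algebraic $2$-complexes.
\begin{enumerate}
\item $P(C)$ and $P(C')$ are stably isomorphic, and if they are isomorphic then $C\simeq C'$.
\item Suppose that $\chi(C)=\chi(C')=1$, and let $S$ be a finite set of primes including those dividing $|G|$. Let $M$ be a chain map from $C'$ to $C$, defined after localizing at $S$, which induces the identity on $H_0$ and an isomorphism on $H_2$. Then $P(C')$ is isomorphic to the lattice $P'$ in $\Q\otimes P(C)=\Q\oplus(\Q\otimes J)$ with $P'_p=P(C)_p$ for $p\in S$ and $P'_p=\Z_p\oplus M(J'_p)$ for $p\notin S$.
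\end{enumerate}
\end{lemma}

\begin{proof}
A chain map $\varphi:C'\to C$ over the identity of $\Z$ respects the extension classes. It therefore extends to the complexes obtained by adjoining $P(C')$ and $P(C)$ in degree 3, and is then a homology equivalence of projective complexes. This gives the stable isomorphism. In the same way $M$ extends to an isomorphism between the localizations of $P(C')$ and $P(C)$. The extensions split uniquely at primes not in $S$, and (2) follows.

Suppose that $P(C')\cong P(C)$. By \cite{Sw60} this module is the sum of a projective of rank 1 and a free module. Elementary automorphisms and $-1$ thus act transitively on its primitive $G$-invariant elements. So we may assume that the isomorphism is the identity on $\Z$. It induces an isomorphism $\psi:J'\to J$ which respects the extension classes. Hence $\psi-\varphi|_{J'}$ lifts to $P(C)$. The lift extends over $C'_2$, since $\mathrm{Ext}^1_\Lambda(N,\Lambda)=0$ if $N$ is $\Z$-free. On adding the composite $C_2'\to P(C)\to J$ to $\varphi$ we obtain a homology equivalence.
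\end{proof}

Let $D$ be the product of those simple factors of $A$ which are totally definite quaternion algebras. An irreducible complex representation $\rho$ is {\it definite} if it factors through $D$. Its image is then a nonabelian subgroup of $SU(2)$, the group of unit quaternions.

Let $s\in G$ and $\xi\in A$. If $\rho$ is definite and $\rho(s)\neq\pm1$ let $\kappa_\rho(\xi)$ be the product of the two off-diagonal entries of $\rho(\xi)$, with respect to an eigenbasis for $\rho(s)$. We say that $(s,\xi)$ is {\it separating} if $\rho(s)\neq\pm1$ and $\kappa_\rho(\xi)\neq0$ for all definite $\rho$, and each definite $\rho$ is determined by $\tr\rho(s)$ and $\kappa_\rho(\xi)$.

Suppose that $(s,\xi)$ is separating. Let $D_\nu$ be the product of the factors of $D$ in which $s$ has order $\nu$, and let $\mathbf{G}_\nu$ be the $\Q$-group of elements of reduced norm 1 in $D_\nu$. Let $\ell\equiv1$ mod $|G|$ be a prime, and let $\omega\in\Z_\ell$ be a root of unity of order $\nu$. Then $\Q_\ell\otimes D_\nu$ is a product of copies of $M_2(\Q_\ell)$. Let $e_\omega$ be the idempotent of this algebra which projects onto the $\omega$-eigenspaces of $s$, and let $E_\omega=e_{\omega^{-1}}\xi e_\omega$. Then $E_\omega^2=0$. Let $N=1+\Q_\ell E_\omega$, and let $\Af$ be the ring of finite ad\`eles.

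We shall use three known results.
\begin{enumerate}
\item[(a)] {\it Strong approximation} \cite[Theorem 7.12]{PR94}. Let $B$ be a central simple algebra over a number field. If its norm 1 group is noncompact at a place $v$, then the global elements of norm 1 are dense in the ad\`elic ones away from $v$.
\item[(b)] {\it Ratner's theorem} \cite[Theorem 2]{Ra95}. Let $\Gamma$ be a lattice in $SL_2(\Q_\ell)^r$ and $N$ a one-parameter unipotent subgroup. Then the closure of $N\Gamma$ is $H\Gamma$, for some closed subgroup $H\geq N$ in which $H\cap\Gamma$ is a lattice.
\item[(c)] Every proper open subgroup of $SL_2(\Q_\ell)$ is bounded \cite{Pr82}.
\end{enumerate}

\begin{lemma}\label{dense}
If $U$ is an open subgroup of $\mathbf{G}_\nu(\Af)$ then $\mathbf{G}_\nu(\Af)=U N\,\mathbf{G}_\nu(\Q)$.
\end{lemma}

\begin{proof}
Let $L=\mathbf{G}_\nu(\Q_\ell)$. We may assume that $U=U_\ell\times U^\ell$ is compact, where $U_\ell\leq L$ and $U^\ell$ is supported away from $\ell$. Then $\Gamma=\mathbf{G}_\nu(\Q)\cap(L\times U^\ell)$ projects to a cocompact lattice in $L$. Let $H$ be as in (b), and let $\mathbf{H}$ be the Zariski closure of $H\cap\Gamma$. This is a $\Q$-subgroup of $\mathbf{G}_\nu$.

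We have $N\leq\mathbf{H}(\Q_\ell)$, by the usual argument for Borel density. Indeed, $\mathbf{H}$ is the stabilizer of a line in some representation of $\mathbf{G}_\nu$. The invariant measure on $H/(H\cap\Gamma)$ gives a finite $N$-invariant measure on the projective space, with this line in its support. Every point converges to an $N$-fixed point under $1+\tau E_\omega$, as $\tau\to\infty$. Hence the measure is supported on the fixed points, and $N$ fixes the line.

Let $\mathfrak{h}$ be the Lie algebra of $\mathbf{H}$ over $\overline{\Q}$. It contains $E_\omega$, and so contains the Galois conjugates $E_\zeta$, for all $\zeta$ of order $\nu$. The elements $E_\zeta$ and $E_{\zeta^{-1}}$ have nonzero components in just those $\rho$ with $\tr\rho(s)=\zeta+\zeta^{-1}$. Their bracket has components $\pm\kappa_\rho(\xi)\,\mathrm{diag}(1,-1)$. Thus the components of $E_\zeta$ are eigenvectors for the adjoint action of this bracket, with distinct eigenvalues, and so each lies in $\mathfrak{h}$. As $\zeta$ varies these components generate all the factors $\mathfrak{sl}_2$. Hence $\mathbf{H}=\mathbf{G}_\nu$.

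The Lie algebra of the $\ell$-adic group $H$ is invariant under $H\cap\Gamma$, and is therefore an ideal. Hence if $L_i$ is a factor $SL_2(\Q_\ell)$ of $L$ in which $E_\omega\neq0$ then $H\cap L_i$ is open in $L_i$. It is normalized by $N$, so is unbounded, and so $L_i\leq H$, by (c). There is such an $L_i$ for each simple factor of $D_\nu$. Therefore $H\Gamma$ is dense in $L$, by (a), and so $L=U_\ell N\Gamma$. Finally $\mathbf{G}_\nu(\Af)=U^\ell L\,\mathbf{G}_\nu(\Q)$, by (a) again, and the lemma follows.
\end{proof}

Let $P\subset A$ be a projective module of rank 1, and let $\eta$ be a central idempotent of $A$ which is 1 on $D$. Fix an integer $a_0\geq0$, and let
\[
\alpha=as-b\quad\text{and}\quad\alpha_0=a_0s-(a_0+1).
\]
Then $\alpha$ divides $b^{|G|}-a^{|G|}$ in $\Lambda$, and so $\alpha$ and $\alpha_0$ are invertible in $A$. Let $S$ be a finite set of primes, including those dividing $|G|$, such that $P_p=\Lambda_p$, $\xi\in\Lambda_p$ and $\alpha_0\in\Lambda_p^\times$ for all $p\notin S$. For $p\notin S$ the ring $\Lambda_p$ is a product of matrix rings over discrete valuation rings. Let $S(a)$ be the set of prime divisors of $b^{|G|}-a^{|G|}$ which are not in $S$. These primes do not divide $ab$.

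\begin{lemma}\label{all}
Let $(s,\xi)$ be separating. Suppose that for each $a>0$ sufficiently close to $a_0$ at the primes in $S$, and each choice of $\delta_p\in p\Z_p$ for $p\in S(a)$, we are given a $\Lambda$-lattice $P'\subset P$ such that
\begin{enumerate}
\item $P'_p=P_p$, if $p\notin S(a)$;
\item $\Lambda_p/P'_p\cong\eta\Lambda_p/\eta\Lambda_p\alpha$, if $p\in S(a)$;
\item $P'_p$ agrees with $\{\lambda\in\Lambda_p\mid\lambda(1+\delta_p\xi)\in\Lambda_p\alpha\}$ in $D$, if $p\in S(a)$.
\end{enumerate}
Then every projective module of rank $1$ which is stably isomorphic to $P$ is isomorphic to one of these lattices.
\end{lemma}

\begin{proof}
If $g$ is a finite id\`ele of $A$ let $Pg$ be the lattice with completions $P_pg_p$. Projective $\Lambda$-modules are locally free \cite{Sw60}, and so those of rank 1 have this form. By Fr\"ohlich's description of the class group \cite[\S49]{CR87}, $Pg$ is stably isomorphic to $P$ if and only if $\mathrm{nr}(g)\in\mathrm{nr}(A^\times)\prod_p\mathrm{nr}(\Lambda_p^\times)$, where $\mathrm{nr}$ is the reduced norm. Thus we need only consider $Pg$ with $\mathrm{nr}(g)=1$.

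Write $A=A'\times\prod_\nu D_\nu$. The stabilizer of $P$ among the id\`eles of norm 1 contains a product $U'\times\prod U_\nu$ of open subgroups of the corresponding factors. The isomorphism class of $Pg$ depends only on the double cosets of the components of $g$, with respect to these subgroups on the left and the global elements of norm 1 on the right. For $A'$ there is just one double coset, by (a).

Choose distinct primes $\ell_\nu\equiv1$ mod $|G|$ outside $S$, and roots of unity $\omega_\nu\in\Z_{\ell_\nu}$ of order $\nu$. By Lemma \ref{dense} the double coset of $g$ in $D_\nu$ contains $1+\tau_\nu E_{\omega_\nu}$, for some $\tau_\nu\in\Q_{\ell_\nu}$. Fix $r\geq1$ such that each $\ell_\nu^r\tau_\nu$ is integral. Choose $a>0$ such that each $a\omega_\nu-b$ has $\ell_\nu$-adic valuation $2r$, and so close to $a_0$ at the primes in $S$ that the hypothesis applies and
\[
\theta=(1-\eta)+\eta\alpha^{-1}\alpha_0
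\]
stabilizes $P_p$ for all $p\in S$. Then each $\ell_\nu$ is in $S(a)$. Let $\delta_p=0$ for the other primes in $S(a)$. By (1) and (2), $P'\cong P'\theta=Pg'$ for some id\`ele $g'$ of norm 1 which is supported on $S(a)$. It remains to compute the components of $g'$ in $D$.

If $\delta_p=0$ then $P'_p\theta$ agrees with $\Lambda_p$ in $D$. Let $\ell=\ell_\nu$ and $\omega=\omega_\nu$, and take $\delta=\delta_\ell\in\ell^r\Z_\ell$. In a factor of $\Q_\ell\otimes D$ in which $\omega$ is not an eigenvalue of $s$ the element $\alpha$ is a unit, and $P'_\ell\theta$ again agrees with $\Lambda_\ell$. In the other factors we may identify $\Lambda_\ell$ with $M_2(\Z_\ell)$ so that $\alpha=\mathrm{diag}(\alpha_1,\alpha_2)$, where $\alpha_1=a\omega-b$, and $\alpha_2=a\omega^{-1}-b$ is a unit. The condition in (3) is that $\lambda$ should annihilate the first column of $1+\delta\xi$ modulo $\ell^{2r}$. Since $\delta^2\equiv0$, this column is congruent to a unit multiple of the first column of $1+\delta E_\omega$. Hence in these factors $P'_\ell=\Lambda_\ell\alpha(1-\delta E_\omega)$, and
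\[
P'_\ell\theta=\Lambda_\ell(1-\delta\alpha_2\alpha_1^{-1}E_\omega)\alpha_0
=\Lambda_\ell(1+\delta\mu\ell^{-2r}E_\omega),
\]
where $\mu\in\Z_\ell^\times$ is independent of $\delta$ and of the factor. Let $\delta=\mu^{-1}\ell^{2r}\tau_\nu$. Then we may take the component of $g'$ in $D_\nu$ to be $1+\tau_\nu E_{\omega_\nu}$, for every $\nu$, and so $P'\cong Pg$.
\end{proof}

\section{The 2-complexes with these groups}

Suppose that $G$ has period dividing 4 and has a balanced presentation, with 2-complex $K$. Stably isomorphic projective $\Lambda$-modules of the same rank $\geq2$ are isomorphic \cite[\S41]{CR87}. Hence every algebraic 2-complex with $\chi\geq2$ is realized by a wedge of $K$ with 2-spheres, by Lemma \ref{class}. To prove the D2 property it remains to realize each projective of rank 1 in the stable class as $P(C')$, where $C'$ is the Fox-Lyndon complex of a balanced presentation.

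\begin{theorem}\label{main}
The group $G=Q(8,k,l)\times\Z/d$ has the D2 property.
\end{theorem}

\begin{proof}
We first find a separating pair, with $s=z$. Let $\xi_0=(1+z)X$, and let $\rho$ be definite. Since $\rho(G)$ is a nonabelian subgroup of $SU(2)$, the factor $\Z/d$ acts trivially and the involution of $G$ acts as $-1$. Hence $\rho(z)$ has order 4, while $\rho(X)$ and $\rho(Y)$ have orders $4k'$ and $4l'$, where $k'\mid k$ and $l'\mid l$. A unit quaternion which inverts a nonreal one has order 4, and so $k'=1$ or $l'=1$. Thus at least one of $\rho(X)$ and $\rho(Y)$ has trace 0. Since $\rho(zX)=-\rho(z^{-1}X)=-\rho(Y^{-1})$, we have
\[
\tr\rho(\xi_0)=\tr\rho(X)-\tr\rho(Y).
\]
This is $\zeta+\zeta^{-1}$, for a root of unity $\zeta$ of order $4k'l'$. Since $(k,l)=1$ it determines $k'$ and $l'$, and hence both traces. Together with $\tr\rho(XY)=0$, these determine $\rho$. Moreover $\kappa_\rho(\xi_0)=2\kappa_\rho(X)\neq0$, since $z$ and $X$ generate $G$.

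For an integer $c_0$ let $\beta_0=1+c_0\xi_0$. This is invertible in $A$ for all but finitely many $c_0$. If $\xi=\beta_0^{-1}\xi_0$ then the off-diagonal entries of $\rho(\xi)$ are those of $\rho(\xi_0)$ divided by $\det\rho(\beta_0)$, and so
\[
\kappa_\rho(\xi)=\kappa_\rho(\xi_0)\,(1+c_0\tr\rho(\xi_0)+2c_0^2)^{-2}.
\]
Distinct $\rho$ give distinct nonzero rational functions of $c_0$. Therefore we may fix $c_0$ so that $(z,\xi)$ is separating.

Let $C$ be the Fox-Lyndon complex of the presentation in Lemma \ref{star}, and let $J=H_2(C)$. If $(\lambda_1,\dots,\lambda_4)$ is a 2-cycle then differentiation with respect to $z$ gives $\lambda_4=\lambda_3(1+z)$. If $\lambda_4=0$ then differentiation with respect to $x$ and $y$ gives $\lambda_1(1+x)=\lambda_2(1+y)=0$. As $1+x$ and $1+y$ are invertible in $D$, the coordinate $\lambda_3$ is injective on $D\otimes_\Lambda J\cong D$. Hence we may identify $\Q\otimes P(C)$ with $A$, by an isomorphism which is given in $D$ by $\lambda=\lambda_3\beta_0$. Let $P=P(C)$, $\eta=1$ and $a_0=0$. Choose $S$ as in \S2, and so that $\beta_0\in\Lambda_p^\times$ for all $p\notin S$.

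Let $a>0$ be divisible by every prime in $S$, and let $\delta_p\in p\Z_p$ be given for $p\in S(a)$. Then $S(a)$ contains every prime divisor of $b^{|G|}-a^{|G|}$. Choose $c$ so that $ac\equiv c_0+\delta_p$ modulo the $p$-part of this number, for each $p\in S(a)$. To the same modulus,
\[
\beta=1+ac\xi_0\equiv\beta_0(1+\delta_p\xi).
\]
Thus $\beta\in\Lambda_p^\times$, and Lemma \ref{starw} gives a balanced presentation for $G$. Let $C'$ be its Fox-Lyndon complex.

The generator $w$ and the last relator span a subcomplex $\Lambda\to\Lambda$ of $C'$, with differential given by right multiplication by $\alpha=az-b$. The quotient complex is $C$. Since $H_1(C')=0$ there is an exact sequence
\[
0\to J'\to J\to\Lambda/\Lambda\alpha\to0.
\]
The last term is finite, and is supported on $S(a)$. Hence Lemma \ref{class}(2) identifies $P(C')$ with a lattice satisfying (1) and (2) of Lemma \ref{all}. If $(\lambda_1,\dots,\lambda_4)\in J$ then the $w$-coordinate of the boundary of $(\lambda_1,\dots,\lambda_5)$ is
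\[
a\lambda_3+a^2c\lambda_4X+\lambda_5\alpha=a\lambda_3\beta+\lambda_5\alpha.
\]
Thus for $p\in S(a)$ the submodule $J'_p$ is defined by the condition $\lambda_3\beta\in\Lambda_p\alpha$, which gives (3). The theorem now follows from Lemmas \ref{all} and \ref{class}.
\end{proof}

\begin{theorem}\label{second}
If $4\mid n$ or $m=1$ then $G=G(n,j,m,\sigma)$ has the D2 property.
\end{theorem}

\begin{proof}
Let $\rho$ be definite. If $\rho(u)\neq1$ then $\rho(x)$ has order 4, since it inverts $\rho(u)$, and then $\rho(y)$ has order 4 also. This contradicts $x^n=y^{2j}$, since in this case $4\mid n$ and $j$ is odd. Hence $\rho(u)=1$, and so $\rho(x)\neq\pm1$ and $\rho(y)^2=-1$. Thus $\rho$ is determined by $\tr\rho(x)$, and $\rho(y)$ interchanges the eigenspaces of $\rho(x)$. Therefore $(s,\xi)=(x,y^{-1})$ is separating.

Let $C'$ be the Fox-Lyndon complex of a presentation as in Lemma \ref{klein}, with relators $r_1,r_2,r_3$, and let $\alpha=ax-b$ and $\beta=ac+by$. Let $C$, $\alpha_0$ and $\beta_0$ correspond to the parameters $a_0=(m-1)/2$ and $c_0=\sigma$. Let $\varepsilon=\frac1m\sum_{i<m}u^i$. This is a central idempotent of $A$. Over $(1-\varepsilon)A$ the Fox derivatives depend only on $a$ and $c$ modulo $m$, and so $C'$ and $C$ have the same differentials there. Over $\varepsilon A$ we have
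\[
\partial r_2=\alpha\,\partial u\quad\text{and}\quad\partial r_3=\beta\,\partial u+\partial r,
\]
where $r=x^ny^{-2j}$ and $\partial$ denotes the vector of Fox derivatives. Hence there is a rational chain isomorphism $M$ from $C'$ to $C$, which is the identity in degrees 0 and 1, and is given in degree 2 by
\[
M(\lambda_1,\lambda_2,\lambda_3)=
\bigl(\lambda_1,\ \lambda_2+\varepsilon(\lambda_2(\alpha-\alpha_0)+\lambda_3(\beta-\beta_0))\alpha_0^{-1},\ \lambda_3\bigr).
\]

Let $\eta$ be the idempotent of the factors of $\varepsilon A$ in which $x\neq1$, and let $p$ be a prime not dividing $|G|$. Since $\langle x\rangle$ is normal modulo $\langle u\rangle$, the element $x-1$ is a unit in $\eta\Lambda_p$. Now $(x-1)\partial r\in\Lambda\partial r_1$, since $[x,r]$ is a consequence of $r_1$, and $\partial r_1/\partial y=1-x^{-1}$. So for each $\lambda_3\in\eta\Lambda_p$ there is a unique $\lambda_1\in\eta\Lambda_p$ with $\lambda_1\partial r_1+\lambda_3\partial r=0$. Hence the third coordinate gives an isomorphism
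\begin{equation}\tag{$*$}
\eta J'_p\cong\{\lambda_3\in\eta\Lambda_p\mid\lambda_3\beta\in\Lambda_p\alpha\}.
\end{equation}
Over $(\varepsilon-\eta)A$ we have $\alpha=\alpha_0=-1$, so that $\lambda_2$ is determined integrally by $\lambda_3$. Therefore $M$ maps $(1-\eta)J'_p$ onto $(1-\eta)J_p$.

Identify $\Q\otimes P(C)$ with $A$, by an isomorphism which is given in $\eta A$ by $\lambda=\lambda_3y$. Let $P=P(C)$, and choose $S$ as in \S2. If $(a,c)$ is close enough to $(a_0,c_0)$ at the primes in $S$ then $c\equiv\sigma$ mod $m$, the integers $a+b$ and $m$ have the same valuations at these primes, and $M$ is an isomorphism after localizing at $S$.

Given such an $a$ and the $\delta_p$, choose $c$ close to $c_0$ at the primes in $S$ and close to $b\delta_p/a$ at each $p\in S(a)$. Every prime factor of $a+b$ outside $S$ lies in $S(a)$, since $|G|$ is even, and so divides $c$. Hence $(a+b,c^{2j}-(-1)^n)=m$, and Lemma \ref{klein} applies. Since $\lambda_3\beta=b\lambda(1+\frac{ac}{b}y^{-1})$, it follows from Lemma \ref{class}(2) and $(*)$ that $P(C')$ is isomorphic to a lattice satisfying the conditions of Lemma \ref{all}. The theorem follows as before.
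\end{proof}

\section{$PD_3$-complexes with finite fundamental group}

\begin{theorem}\label{final}
Let $G$ be a finite group of cohomological period dividing $4$, which is not of the form $Q(8n,k,l)\times\Z/d$ with $n$ odd and $n,k,l>1$. Then $G$ has the D2 property. Every finite $PD_3$-complex with fundamental group $G$ is homotopy equivalent to $K\cup e^3$, for some finite $2$-complex $K$.
\end{theorem}

\begin{proof}
By the classification of these groups (see \cite{Mi57,Ni21}) we have $G\cong B\times\Z/d$, where $B$ is one of the following:
\begin{enumerate}
\item a cyclic group, $D_{2n}$ with $n$ odd, a generalized binary tetrahedral group $P'_{8\cdot3^i}$, or the binary octahedral or icosahedral group;
\item $P''_{48n}$, with $n>1$ odd;
\item $\Z/n\rtimes_{-1}\Z/2^i$ with $n$ odd and $i\geq2$, or $Q(8n,k,l)$ with $n$ even;
\item $Q(8n,k,l)$ with $n$ odd.
\end{enumerate}
In case (1) the D2 property is proved in \cite{Ni21}. It is also shown there that the groups in case (2) have at most two 1-dimensional quaternionic representations, and so have the D2 property if they have balanced presentations \cite[Corollary B]{Ni21}. These are provided by Lemma \ref{oct}. Case (3) follows from Theorem \ref{second}. In case (4) one of $n,k,l$ is 1, and after permuting them we may apply Theorem \ref{main}. The final assertion follows from Wall's theorem \cite[Theorem 2.4]{Wa67}.
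\end{proof}

The smallest group not covered is $Q(24,5,7)$, of order 840. The excluded groups have balanced presentations, by Lemma \ref{klein}, and so only the algebraic 2-complexes with $\chi=1$ are in doubt. If $W=W_0\cup e^3$ is Wall's decomposition of a finite $PD_3$-complex with such a group then $W_0\vee S^2$ is homotopy equivalent to a finite 2-complex. Hence {\it every} finite $PD_3$-complex with finite fundamental group is homotopy equivalent to a finite 3-complex with at most two 3-cells.

Is one 3-cell enough for the excluded groups? The proof of Theorem \ref{main} uses a generating pair one of whose members has order 4 modulo $\Z/d$. These groups have no such pair, and we do not know the answer.

\end{document}
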